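\documentclass[11pt,reqno]{amsart}

\usepackage{geometry}
\usepackage{amssymb}
\usepackage{mathtools}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Supp}{Supp}
\newcommand{\Fpbar}{\overline{\mathbb F}_p}

\newtheorem{thm}{Theorem}[section]
\newtheorem{alphthm}{Theorem}
\renewcommand{\thealphthm}{\Alph{alphthm}}
\newtheorem{ques}[thm]{Question}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\theoremstyle{definition}
\newtheorem{cons}[thm]{Construction}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{setup}[thm]{Set-up}

\title{Nef divisors without effective multiples over finite fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
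For every prime $p$, we construct a smooth projective rational threefold over a finite field of characteristic $p$ and a nef line bundle on it such that no positive power has a nonzero section. This answers in the negative Moriwaki's question whether every pseudoeffective $\mathbb Q$-divisor over a finite field is $\mathbb Q$-effective.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}\label{sec:introduction}

\subsection{Background}

Over the complex numbers, a nef divisor need not have an effective multiple. The classical examples are a non-torsion divisor of degree zero on a curve, Mumford's divisor on a ruled surface \cite[Chapter~I, Example~10.6]{Har70}, and Nagata's divisor on the blow-up of the plane at sixteen very general points \cite{Nag59}. None of these constructions carries over to $\Fpbar$. Over that field, numerically trivial line bundles are torsion, strongly semistable bundles of degree zero on curves become trivial on finite covers, and very general points are not available.

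The torsion of numerically trivial line bundles on a curve is the function field counterpart of Dirichlet's unit theorem. Moriwaki formulated a higher-dimensional version of the unit theorem for arithmetic varieties \cite{Mor13}, and then proposed the following geometric analogue.

\begin{ques}[{\cite[Question~0.2]{Mor15}}]\label{ques:moriwaki}
Let $X$ be a normal projective variety over $\Fpbar$, and let $D$ be a pseudoeffective $\mathbb Q$-Cartier $\mathbb Q$-divisor on $X$. Is $D$ necessarily $\mathbb Q$-effective, that is, $\mathbb Q$-linearly equivalent to an effective $\mathbb Q$-divisor?
\end{ques}

\begin{rem}
The rationality of the coefficients is the point of the question. The version for $\mathbb R$-divisors already fails on the square of an elliptic curve \cite[Example~3.2]{Mor15}.
\end{rem}

\subsection{History of the question}

We review three strands of earlier work.

\medskip

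\noindent\textbf{Positive results.} The answer is affirmative on toric varieties (see \cite[Proposition~4.9]{BMPS16}). Moriwaki proved that it is affirmative on projective bundles over curves and on abelian varieties \cite[Theorem~0.4 and Proposition~0.5]{Mor15}. The first of these results extends work of Biswas and Subramanian on ruled surfaces \cite{BS11}. An affirmative answer for all surfaces would settle Keel's question whether a strictly nef divisor on a surface over $\Fpbar$ is ample \cite[Question~0.9]{Kee99}. Related conjectures on surfaces are discussed by Langer \cite{Lan13}.

\medskip

\noindent\textbf{Semiampleness.} By work of Artin \cite{Art62}, nef and big divisors on surfaces over $\Fpbar$ are semiample, and Keel \cite{Kee99} gave a semiampleness criterion in all dimensions. Totaro answered questions of Keel and Mumford by finding nef divisors over finite fields which are not semiample \cite[Theorem~6.1]{Tot09}. His divisors are effective, so they do not bear on Question~\ref{ques:moriwaki}, as noted in \cite{Mor15}.

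\medskip

\noindent\textbf{The arithmetic problem.} Chen and Moriwaki \cite{CM15} disproved the arithmetic version. They used canonical metrics of algebraic dynamical systems, whose preperiodic points have height zero and obstruct small sections. This is the earlier work closest to ours, and the idea of testing a section on the points of canonical height zero is theirs. Question~\ref{ques:moriwaki} is more restrictive in two ways: there is no archimedean place, and the divisor must live on a single projective model.

\subsection{The counterexample}

Our main result is that the answer to Question~\ref{ques:moriwaki} is negative in every characteristic, even for nef divisors on smooth rational threefolds.

\begin{alphthm}[The counterexample]\label{thm:main}
Let $p$ be any prime. There exist a smooth projective threefold $X$ over $\Fpbar$ and a Cartier divisor $D$ on $X$ with the following properties.
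\begin{enumerate}
\item $X$ is obtained from $\mathbb P^3$ by a sequence of blow-ups of points and smooth curves.
\item $D$ is nef, of numerical dimension two.
\item $H^0(X,\mathcal O_X(mD))=0$ for every $m\geq1$. Moreover, no effective $\mathbb R$-divisor is numerically equivalent to $D$.
\end{enumerate}
\end{alphthm}

The pair $(X,D)$ is of course defined over some finite field. We know of no earlier counterexample to Question~\ref{ques:moriwaki}, nef or not, in any dimension.

\begin{cor}\label{cor:all-dimensions}
Let $p$ be a prime, and let $n$ and $\nu$ be integers with $2\leq\nu\leq n-1$. There exists a smooth projective rational variety of dimension $n$ over $\Fpbar$ carrying a nef divisor of numerical dimension $\nu$ which is not $\mathbb Q$-effective.
\end{cor}

\begin{rem}
A nef divisor of numerical dimension $0$ or $n$ on an $n$-fold over $\Fpbar$ is torsion or big, and hence $\mathbb Q$-effective. Thus numerical dimension one is the only value not decided by Corollary~\ref{cor:all-dimensions}. We do not settle that case. In particular, we do not settle Question~\ref{ques:moriwaki} for surfaces, or Keel's question.
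\end{rem}

\subsection{Abelian schemes}

The divisor in Theorem~\ref{thm:main} comes from a N\'eron--Tate height. The absence of sections is caused by the variation of the $p$-rank. Recall that an abelian variety over $\Fpbar$ has $p$-rank $r$ if it has exactly $p^{rn}$ points killed by $p^n$ for every $n\geq1$.

\begin{alphthm}[Varying $p$-rank obstructs effectivity]\label{thm:abelian}
Let $f\colon A\to B$ be an abelian scheme of relative dimension $d\geq1$ over a smooth projective connected curve over $\Fpbar$. Let $L$ be an $f$-ample line bundle on $A$ which is trivial along the zero section and satisfies $[-1]^*L\simeq L$. Then $L$ is nef, of numerical dimension $d$. If two closed fibers of $f$ have different $p$-ranks, then no effective $\mathbb R$-divisor on $A$ is numerically equivalent to $L$.
\end{alphthm}

Some hypothesis on the family is needed, as constant abelian schemes show.

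\subsection{Projective bundles over abelian varieties}

If one asks only for pseudoeffectivity, there is a second obstruction, which is independent of the characteristic. It shows that Moriwaki's results on projective bundles and on abelian varieties cannot be combined.

\begin{alphthm}[A split projective bundle]\label{thm:bundle}
Let $E$ be an elliptic curve over an algebraically closed field. There exist divisors $D_1,D_2$ on $E^4$ such that the tautological divisor of
\[
\mathbb P_{E^4}\bigl(\mathcal O(D_1)\oplus\mathcal O(D_2)\bigr)
\]
is pseudoeffective but not $\mathbb Q$-effective.
\end{alphthm}

Split projective bundles over abelian surfaces were used by Cutkosky \cite{Cut86} to produce irrational Zariski decompositions; see also \cite[Section~2.3.B]{Laz04}. There a rational segment leaves the nef cone at an irrational point. In Theorem~\ref{thm:bundle}, the segment meets the nef cone in a single point, and that point is irrational.

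\subsection{Sketch of the proofs}

In Theorem~\ref{thm:abelian}, the bundle $L$ has degree zero on every torsion multisection, and every closed point of $A$ lies on one. Hence the support of an effective divisor in the class of $L$ contains each torsion multisection that it meets. Where the $p$-rank drops, infinitely many torsion multisections pass through each point. Following them to a fiber of larger $p$-rank, we find that the support is invariant there under an infinite group of translations. This contradicts ampleness on that fiber.

For Theorem~\ref{thm:main}, we need such an abelian scheme with a unirational finite quotient. We write down a family of curves of genus two whose equation is linear in the parameter $t$. Linearity makes the total space of the associated Kummer surfaces unirational. In odd characteristic, we arrange that branch points collide only in triples, so that the Jacobian has potentially good reduction everywhere. A theorem of Oort then forces the $p$-rank to vary. In characteristic two, we use an Artin--Schreier family and compute the $p$-ranks directly.

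\subsection{Structure of the paper}

Section~\ref{sec:preliminaries} collects conventions and external results. Section~\ref{sec:abelian} proves Theorem~\ref{thm:abelian}. Section~\ref{sec:pencil} constructs the curves of genus two and determines their degenerations. Theorem~\ref{thm:main} and Corollary~\ref{cor:all-dimensions} are deduced in Section~\ref{sec:main-proof}. Section~\ref{sec:bundle}, which can be read independently, proves Theorem~\ref{thm:bundle}.

\section{Preliminaries}\label{sec:preliminaries}

Except in Section~\ref{sec:bundle}, the ground field is $k=\Fpbar$. Varieties are integral.

\subsection{Divisors}

A Cartier divisor or line bundle $N$ on a normal projective variety $Y$ is \emph{$\mathbb Q$-effective} if some positive multiple has a nonzero section. It is \emph{pseudoeffective} if its numerical class is a limit of classes of effective $\mathbb R$-Cartier divisors. Nef divisors are pseudoeffective. If $N$ is nef and $\dim Y=n$, its \emph{numerical dimension} $\nu(N)$ is the largest $j$ with $N^j\cdot H^{n-j}>0$, where $H$ is ample.

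\begin{lem}\label{lem:pullback}
Let $\psi\colon X\to Y$ be a surjective generically finite morphism of normal projective varieties, and let $N$ be a Cartier divisor on $Y$. Then $N$ is nef, respectively $\mathbb Q$-effective, if and only if $\psi^*N$ is. In the nef case, $\nu(\psi^*N)=\nu(N)$.
\end{lem}

\begin{proof}
The assertion on nefness follows from the projection formula. Nonzero sections pull back to nonzero sections. Conversely, if $m\psi^*N\sim\Delta\geq0$, then $m(\deg\psi)N\sim\psi_*\Delta\geq0$.

Let $H$ and $H'$ be ample on $Y$ and $X$. Since $\psi^*H$ is nef and big, both $c\psi^*H-H'$ and $cH'-\psi^*H$ are $\mathbb Q$-effective for large $c$. Replacing one factor at a time, we see that for nef $N$ the number $(\psi^*N)^j\cdot(H')^{n-j}$ is positive exactly when
\[
(\psi^*N)^j\cdot(\psi^*H)^{n-j}=(\deg\psi)\,N^j\cdot H^{n-j}
\]
is positive.
\end{proof}

\begin{thm}[Numerical effectivity, {\cite[Lemma~1.4 and Proposition~1.5]{Mor15}}]\label{thm:numerical}
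A Cartier divisor on a smooth projective variety over $k$ which is numerically equivalent to an effective $\mathbb R$-divisor is $\mathbb Q$-effective.
\end{thm}

The next theorem, due to Abhyankar, holds in every characteristic.

\begin{thm}[Principalization, {\cite{Abh66}; see \cite[Theorem~1.3]{Cut09}}]\label{thm:principalization}
Let $\mathcal I$ be a nonzero ideal sheaf on a smooth threefold $V$ over an algebraically closed field. There is a composition $X\to V$ of blow-ups of points and smooth curves such that $\mathcal I\mathcal O_X$ is invertible.
\end{thm}

\subsection{Curves and abelian surfaces}

A stable curve is \emph{of compact type} if its dual graph is a tree.

\begin{thm}[Stable reduction and Jacobians, {\cite{DM69}, \cite[Chapter~9]{BLR90}}]\label{thm:stable}
Let $C$ be a smooth projective geometrically connected curve of genus at least two over $K=k(t)$. There is a finite Galois extension $K'/K$ such that $C_{K'}$ extends to a stable curve $\mathcal C\to B$, where $B$ is the smooth projective curve with function field $K'$. The stable extension is unique and commutes with further finite extension of $K'$.

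If all fibers are of compact type, then $\Pic^0_{\mathcal C/B}$ is a principally polarized abelian scheme. Its fiber over a closed point $b$ is the product of the principally polarized Jacobians of the components of $\mathcal C_b$.
\end{thm}

Fix an odd prime $\ell\neq p$. Let $\mathcal A_{2,\ell}$ be the moduli scheme over $k$ of principally polarized abelian surfaces with full level $\ell$ structure.

\begin{thm}[Quasi-affineness, {\cite[Theorem~1.2]{Oor01}}]\label{thm:oort}
Every Ekedahl--Oort stratum of $\mathcal A_{2,\ell}$ is quasi-affine. In particular, the locus of $p$-rank two and the locus of $p$-rank one, each of which is a single stratum, are quasi-affine.
\end{thm}

\section{Abelian schemes with varying \texorpdfstring{$p$}{p}-rank}\label{sec:abelian}

This section is devoted to Theorem~\ref{thm:abelian}.

\subsection{Torsion multisections}

We begin with the standard properties of torsion points and their reductions.

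\begin{setup}\label{setup:abelian}
Let $f\colon A\to B$ and $L$ be as in Theorem~\ref{thm:abelian}. Thus $A$ is a smooth projective variety of dimension $d+1$. Let $\Omega$ be an algebraic closure of $k(B)$, and let $\Lambda$ be the torsion subgroup of the group $A(\Omega)$ of points of the geometric generic fiber. For $P\in\Lambda$, let $T_P\subset A$ be the closure of the image of $P$. It is an integral curve, finite over $B$.

For each closed point $b\in B$, choose a valuation ring $R_b$ of $\Omega$ dominating $\mathcal O_{B,b}$. Its residue field is $k$. By properness, each point of $A(\Omega)$ extends uniquely over $R_b$. This gives a reduction homomorphism
\[
\rho_b\colon\Lambda\to A_b(k),
\qquad\text{with }\rho_b(P)\in T_P.
\]
We write $r(b)$ for the $p$-rank of $A_b$.
\end{setup}

\begin{lem}\label{lem:height}
In Set-up~\ref{setup:abelian}, the bundle $L$ is nef, $\nu(L)=d$, and $L\cdot T_P=0$ for every $P\in\Lambda$.
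\end{lem}

\begin{proof}
By the theorem of the cube, $[n]^*L$ and $L^{n^2}$ are isomorphic on each fiber of $f$. By the seesaw theorem, they differ by the pullback of a line bundle on $B$; see \cite[Sections~5--6]{Mum70}. Both are trivial along the zero section, so
\begin{equation}\label{eq:cube}
[n]^*L\simeq L^{n^2}.
\end{equation}
Choose a line bundle $M$ on $B$ such that $L\otimes f^*M$ is ample. Its pullback $L^{n^2}\otimes f^*M$ by the finite morphism $[n]$ is ample for every $n\geq1$. Letting $n\to\infty$ shows that $L$ is nef.

Since $[2]$ has degree $4^d$, formula \eqref{eq:cube} gives $4^{d+1}c_1(L)^{d+1}=4^dc_1(L)^{d+1}$. Hence $c_1(L)^{d+1}=0$. On the other hand, $c_1(L)^d\cdot A_b>0$. Therefore $\nu(L)=d$.

Finally, if $nP=0$, then $[n]$ maps $T_P$ onto the zero section, and
\[
n^2(L\cdot T_P)=L\cdot[n]_*T_P=0.\qedhere
\]
\end{proof}

\begin{lem}\label{lem:reduction}
In Set-up~\ref{setup:abelian}, let $b,c\in B$ be closed points.
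\begin{enumerate}
\item The homomorphism $\rho_b$ is surjective.
\item If $r(b)>r(c)$, then the subgroup $\rho_b(\ker\rho_c)$ of $A_b(k)$ is infinite.
\end{enumerate}
\end{lem}

\begin{proof}
The scheme $A[n]\times_B\Spec R_b$ is finite and flat over $R_b$. By flatness, a point $x$ of its special fiber is a specialization of a point $P$ of its generic fiber. This point is $\Omega$-rational, and its closure is the section over $R_b$ extending it. Hence $\rho_b(P)=x$. We have shown that
\begin{equation}\label{eq:onto}
\rho_b(\Lambda[n])=A_b(k)[n]\qquad\text{for every }n\geq1.
\end{equation}
Every point of $A_b(k)$ is defined over a finite field and is therefore torsion. This proves (1).

The subgroup $\Lambda[p^n]\cap\ker\rho_c$ has index at most $p^{r(c)n}$ in $\Lambda[p^n]$. By \eqref{eq:onto}, its image under $\rho_b$ has index at most $p^{r(c)n}$ in a group of order $p^{r(b)n}$. So this image has at least $p^n$ elements. As $n$ is arbitrary, (2) follows.
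\end{proof}

\subsection{The obstruction}

We now compare an effective divisor on two fibers.

\begin{proof}[Proof of Theorem~\ref{thm:abelian}]
The first assertion is contained in Lemma~\ref{lem:height}. Choose closed points $b,c$ with $r(b)>r(c)$. Suppose that $\Delta\equiv L$ is an effective $\mathbb R$-divisor, and put $S=\Supp\Delta$.

\medskip

\noindent\textbf{Step 1.} We show that, for every $P\in\Lambda$ and every closed point $b'\in B$,
\begin{equation}\label{eq:dichotomy}
\rho_{b'}(P)\in S\quad\Longleftrightarrow\quad T_P\subset S.
\end{equation}
If $T_P\not\subset S$, then each component of $\Delta$ has nonnegative degree on $T_P$, and this degree is positive when the component meets $T_P$. Since $\Delta\cdot T_P=0$ by Lemma~\ref{lem:height}, the curve $T_P$ is disjoint from $S$. As $\rho_{b'}(P)\in T_P$, this proves \eqref{eq:dichotomy}.

\medskip

\noindent\textbf{Step 2.} We show that $Z=S\cap A_b$ is a proper closed subset of $A_b$, invariant under translation by $\Gamma=\rho_b(\ker\rho_c)$.

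If $Z=A_b$, then \eqref{eq:dichotomy} gives $T_P\subset S$ for every $P\in\Lambda$. By Lemma~\ref{lem:reduction}(1), these curves contain all closed points of $A$. This is impossible because $S\neq A$.

Let $x\in Z(k)$ and $\gamma\in\Gamma$. Write $x=\rho_b(P)$ and $\gamma=\rho_b(Q)$ with $P,Q\in\Lambda$ and $\rho_c(Q)=0$. By \eqref{eq:dichotomy} at $b$, we have $T_P\subset S$. Hence
\[
\rho_c(P+Q)=\rho_c(P)\in S.
\]
By \eqref{eq:dichotomy} at $c$, we have $T_{P+Q}\subset S$. Thus $x+\gamma=\rho_b(P+Q)$ belongs to $Z$.

\medskip

\noindent\textbf{Step 3.} We contradict the ampleness of $L$ on $A_b$.

The set of points $y\in A_b(k)$ with $Z+y\subset Z$ is closed, being the intersection of the sets $Z-x$ for $x\in Z(k)$. It therefore contains the Zariski closure of $\Gamma$. By Lemma~\ref{lem:reduction}(2), this closure contains an abelian subvariety $A'\subset A_b$ of positive dimension. So $Z$ is a union of cosets of $A'$.

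Since $Z\neq A_b$, some coset of $A'$ is disjoint from $S$. Any curve in that coset has degree zero with respect to $\Delta\equiv L$. This is absurd, because $L\vert_{A_b}$ is ample.
\end{proof}

\section{The pencil and its degenerations}\label{sec:pencil}

Here we construct, in each characteristic, a curve of genus two over $K=k(t)$. Its two essential properties are Propositions~\ref{prop:unirational} and~\ref{prop:family}.

\subsection{The curves}

There are three formulas, according to the characteristic.

\begin{cons}\label{cons:curve}
If $p=2$, let $C$ be the smooth projective curve over $K$ with equation
\begin{equation}\label{eq:curve-even}
y^2+y=x^3+tx+\frac1x.
\end{equation}
If $p$ is odd, let $C$ be the smooth projective curve over $K$ with equation
\begin{equation}\label{eq:curve-odd}
y^2=q(x)\bigl(g(x)-t\,h(x)\bigr),
\end{equation}
where
\[
\begin{array}{lllll}
p\geq5: & g=x^3(x-a), & h=x-1, & q=3x^2-(2a+4)x+3a, & a\notin\{0,1,4\},\\[2pt]
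p=3: & g=x^4+x^2+a^2, & h=x, & q=x^2-a^2, & a\notin\{0,1,-1\}.
\end{array}
\]
The constant $a\in k$ is subject to one further condition. Put
\begin{equation}\label{eq:mu}
\mu=\tfrac43(a-1)\quad\text{if }p\geq5,
\qquad
\mu=1-a^2\quad\text{if }p=3.
\end{equation}
We require $\mu\neq\lambda+2+\lambda^{-1}$ for every $\lambda\in k\setminus\{0,1\}$ for which the elliptic curve $y^2=z(z-1)(z-\lambda)$ is supersingular. There are finitely many such $\lambda$, so only finitely many values of $a$ are excluded.
\end{cons}

The right-hand side of \eqref{eq:curve-even} has poles of orders three and one, so this curve has genus two. The odd case is governed by the following lemma.

\begin{lem}\label{lem:ramification}
Let $p$ be odd. The map $\varphi=g/h\colon\mathbb P^1\to\mathbb P^1$ is separable of degree four, and $q$ has two distinct roots $u_1,u_2$. The ramification index of $\varphi$ is two at $u_1$ and $u_2$, and is one or three at every other point.
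\end{lem}

\begin{proof}
In both cases $g$ and $h$ are coprime, so $\deg\varphi=4$. The poles of $\varphi$ are a triple pole at $\infty$ and a simple pole at the root of $h$.

For $p\geq5$, we have
\[
\varphi'(x)=\frac{x^2q(x)}{(x-1)^2}.
\]
The discriminant of $q$ is $4(a-1)(a-4)$, while $q(0)=3a$ and $q(1)=a-1$. All three are nonzero. Thus $u_1,u_2$ are simple zeros of $\varphi'$, and the index there is two. The only other zero of $\varphi'$ in $k$ is $0$, where the index is three.

For $p=3$, we have $\varphi=x^3+x+a^2/x$ and $\varphi'=q(x)/x^2$. The zeros of $\varphi'$ in $k$ are the simple zeros $\pm a$.
\end{proof}

In particular, $g-th$ has four distinct roots in $\overline K$, none of them in $k$. The right-hand side of \eqref{eq:curve-odd} is therefore a separable sextic, and $C$ has genus two in every characteristic. Let $J$ be its Jacobian.

\begin{prop}[Unirationality]\label{prop:unirational}
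The subfield $K(J)^{\pm}$ of $K(J)$ fixed by $[-1]$ has a finite extension which is purely transcendental of degree three over $k$.
\end{prop}

\begin{proof}
Let $\iota$ be the hyperelliptic involution of $C$. The difference map $C\times_KC\to J$ is surjective and generically finite, and it intertwines $(\iota,\iota)$ with $[-1]$. Hence the fixed field $\mathcal K$ of $(\iota,\iota)$ in $K(C\times_KC)$ is a finite extension of $K(J)^{\pm}$. Let $(x_i,y_i)$ be the coordinates on the two factors, and put
\[
w=y_1+y_2\quad\text{if }p=2,
\qquad
w=y_1/y_2\quad\text{if }p\text{ is odd}.
\]
The extension $K(C\times_KC)/K(x_1,x_2)$ is Galois with group $(\mathbb Z/2)^2$, and the stabilizer of $w$ is generated by $(\iota,\iota)$. Thus $\mathcal K=k(t,x_1,x_2,w)$.

If $p=2$, then
\[
t\,(x_1+x_2)=w^2+w+x_1^3+x_2^3+x_1^{-1}+x_2^{-1}.
\]
If $p$ is odd, then
\[
w^2\,\frac{q(x_2)}{q(x_1)}=\frac{g(x_1)-t\,h(x_1)}{g(x_2)-t\,h(x_2)}.
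\]
The right-hand side is an invertible fractional linear function of $t$ over $k(x_1,x_2)$, because $\varphi(x_1)\neq\varphi(x_2)$. In both cases $t\in k(x_1,x_2,w)$. So $\mathcal K$, which has transcendence degree three over $k$, is generated by three elements.
\end{proof}

\subsection{Stable reductions}

We next compute the stable reduction of $C$ at a point $t_0\in\mathbb P^1(k)$. In odd characteristic, this is an instance of the classical description of the reduction of a hyperelliptic curve by the clusters of its branch points; see \cite{DDMM23}. We give a direct argument, which also covers $p=2$.

Let $\tau$ be a local parameter at $t_0$, let $F=k((\tau))$, and let $v$ be the valuation of $\overline F$ with $v(\tau)=1$.

\begin{defn}\label{defn:chart}
Let $z$ be a generator of $\overline F(x)$ over $\overline F$. Its \emph{Gauss valuation} is the valuation of $\overline F(x)$ given on polynomials by $\sum c_iz^i\mapsto\min v(c_i)$. It has residue field $k(z)$.

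We call $z$ a \emph{chart with reduction $E$} if $C_{\overline F}$ has an equation
\[
\eta^2=R(z)\quad(p\text{ odd}),
\qquad\text{or}\qquad
\eta^2+\eta=R(z)\quad(p=2),
\]
such that $R\in\overline F(z)$ has nonnegative Gauss valuation and the reduced equation defines an integral curve over $k$ with smooth projective model $E$. Two charts are \emph{distinct} if their Gauss valuations differ.
\end{defn}

\begin{lem}\label{lem:charts}
If there is a chart whose reduction $E$ has genus two, then the stable reduction of $C$ at $t_0$ is $E$. If there are two distinct charts whose reductions $E_1,E_2$ have genus one, then the stable reduction consists of $E_1$ and $E_2$ meeting at one point.
\end{lem}

\begin{proof}
Choose a finite extension $F'/F$ over which the charts and their equations are defined and over which $C$ has a regular semistable model. The Gauss valuation of a chart with reduction $E$ extends to a discrete valuation of $F'(C)$ with residue field $k(E)$.

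By Zariski's theorem \cite[Theorem~8.3.26]{Liu02}, such a valuation is defined by a component of the special fiber after finitely many blow-ups of closed points. The exceptional curves are rational. So if $E$ has positive genus, it is the normalization of a component of the semistable reduction, and hence of the stable reduction. Distinct charts give distinct components.

The geometric genera of the components and the first Betti number of the dual graph add up to two. In either case of the lemma, the dual graph is therefore a tree and all remaining components are smooth rational curves. By stability, each of these has valence at least three. A tree with such a vertex has at least three leaves, and each leaf would have positive genus. So there are no remaining components.
\end{proof}

\begin{lem}[Odd characteristic]\label{lem:odd}
Let $p$ be odd. The stable reduction of $C$ at every $t_0\in\mathbb P^1(k)$ is of compact type. For some $t_0$, it consists of two elliptic curves, at least one of which is ordinary.
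\end{lem}

\begin{proof}
The six branch points of $C_{\overline F}\to\mathbb P^1$ are $u_1,u_2$ and the four points of $\varphi^{-1}(t)$. They reduce to the divisor
\[
\Sigma=[u_1]+[u_2]+\varphi^*[t_0]
\]
on $\mathbb P^1_k$. By Lemma~\ref{lem:ramification}, every multiplicity of $\Sigma$ is one or three.

\medskip

\noindent\textbf{Step 1.} Let $P$ be a triple point of $\Sigma$, and let $\xi$ be a coordinate on $\mathbb P^1_k$ vanishing at $P$. We show that the coordinates $\xi_1,\xi_2,\xi_3$ of the three branch points reducing to $P$ satisfy
\begin{equation}\label{eq:equidistant}
v(\xi_1-\xi_2)=v(\xi_1-\xi_3)=v(\xi_2-\xi_3).
\end{equation}
The map $\varphi$ makes $k((\xi))$ a separable field extension of $F$, of degree equal to the ramification index at $P$. The points of $\varphi^{-1}(t)$ reducing to $P$ correspond to the $F$-embeddings of this field in $\overline F$.

Suppose that the index is three. Then $\operatorname{Aut}(\overline F/F)$ permutes $\xi_1,\xi_2,\xi_3$ transitively and preserves $v$. If \eqref{eq:equidistant} failed, the ultrametric inequality would single out a unique closest pair, and the third point would be fixed. This contradicts transitivity.

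Otherwise $P$ is $u_1$ or $u_2$, and $\tau=c\xi^2+\cdots$ with $c\in k^*$. One of the three coordinates is $0$, and the other two have leading terms $\pm\sqrt{\tau/c}$. As $p\neq2$, all three differences have valuation $1/2$.

\medskip

\noindent\textbf{Step 2.} We determine the stable reduction.

For this step, change the coordinate $x$ over $k$ so that $\infty\notin\Supp\Sigma$. Then $C_{\overline F}$ has an equation $y^2=\prod_{i=1}^6(x-e_i)$ with $v(e_i)\geq0$. If $\Sigma$ is reduced, then $x$ is a chart with reduction of genus two.

Suppose that $e_1,e_2,e_3$ reduce to a triple point $P$. Put $\delta=e_2-e_1$ and $z=(x-e_1)/\delta$. Then $\eta=y/\delta^{3/2}$ satisfies
\[
\eta^2=z(z-1)\Bigl(z-\frac{e_3-e_1}{\delta}\Bigr)\prod_{j=4}^6(e_1-e_j+\delta z).
\]
By \eqref{eq:equidistant}, the element $(e_3-e_1)/\delta$ reduces to an element of $k\setminus\{0,1\}$. The last product reduces to a nonzero constant. So each triple point gives a chart with reduction of genus one.

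If there are two triple points, this gives two charts. If $\Sigma=3[P]+[Q_1]+[Q_2]+[Q_3]$ has only one, then $x$ is a second chart. Its reduction is the double cover of $\mathbb P^1$ branched at $P,Q_1,Q_2,Q_3$. In both cases the two charts are distinct, since $x-e_1$ has positive valuation in the chart of $P$ and valuation zero in the other. By Lemma~\ref{lem:charts}, the stable reduction is always of compact type.

\medskip

\noindent\textbf{Step 3.} We find an ordinary component, using the original coordinate $x$.

Let $p\geq5$ and $t_0=\infty$. Then $\Sigma=3[\infty]+[1]+[u_1]+[u_2]$. In the coordinate $z=x-1$, its support consists of $\infty$, $0$, and the two roots $z_1,z_2$ of
\[
q(1+z)=3z^2-2(a-1)z+(a-1).
\]

Let $p=3$ and $t_0=a^3-a$. Then
\[
g-t_0h=(x-a)^2(x^2+2ax+1).
\]
The last factor has discriminant $a^2-1\neq0$ and takes the nonzero values $1$ and $1-a^2$ at $a$ and $-a$. So $a$ is the only triple point of $\Sigma$. In the coordinate $z=(x-a)/(x+a)$, the support of $\Sigma$ consists of $0$, $\infty$, and the two roots $z_1,z_2$ of
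\[
(1-a^2)z^2-2(1-a^2)z+1.
\]

In both cases, Step~2 shows that the stable reduction consists of two elliptic curves, one of which is branched at $0,\infty,z_1,z_2$. This is the Legendre curve with parameter $\lambda=z_1/z_2$, and
\[
\lambda+2+\lambda^{-1}=\frac{(z_1+z_2)^2}{z_1z_2}=\mu,
\]
with $\mu$ as in \eqref{eq:mu}. It is ordinary by the choice of $a$.
\end{proof}

\begin{lem}[Characteristic two]\label{lem:even}
Let $p=2$. For $t_0\in k$, the stable reduction of $C$ at $t_0$ is smooth, and its Jacobian has $2$-rank one. The stable reduction at $t_0=\infty$ consists of two supersingular elliptic curves meeting at one point.
\end{lem}

\begin{proof}
By the Deuring--Shafarevich formula \cite{Sub75}, a separable double cover of $\mathbb P^1_k$ with $m$ branch points has $2$-rank $m-1$. For $t_0\in k$, the coordinate $x$ is a chart with reduction $y^2+y=x^3+t_0x+1/x$. This curve has genus two and two branch points, so Lemma~\ref{lem:charts} gives the first assertion.

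Let $t_0=\infty$, so that $v(t)=-1$. Let $\alpha\in\overline F$ satisfy
\begin{equation}\label{eq:alpha}
\alpha^8+\alpha^5+t^2\alpha^4+\alpha+1=0.
\end{equation}
The Newton polygon has vertices $(0,0)$, $(4,-2)$, and $(8,0)$. Hence there are solutions with $v(\alpha)=-1/2$ and solutions with $v(\alpha)=1/2$.

Put $c=\alpha^2+t+\alpha^{-2}$. Equation \eqref{eq:alpha} says that $c^2=\alpha+\alpha^{-3}$. With $x=\alpha+s$, we obtain
\[
x^3+tx+\frac1x
=\Bigl(\alpha^3+t\alpha+\frac1\alpha\Bigr)+cs+c^2s^2+s^3+\frac{s^3}{\alpha^3(\alpha+s)}.
\]
Choose $c_0\in\overline F$ with $c_0^2+c_0=\alpha^3+t\alpha+\alpha^{-1}$. Then $\eta=y+cs+c_0$ satisfies
\begin{equation}\label{eq:centered}
\eta^2+\eta=s^3+\frac{s^3}{\alpha^3(\alpha+s)}.
\end{equation}

If $v(\alpha)=-1/2$, take $z=s$. The last term of \eqref{eq:centered} has Gauss valuation $2$, so the reduced equation is $\eta^2+\eta=z^3$.

If $v(\alpha)=1/2$, choose $\beta$ with $\beta^3=\alpha$, and take $z=s/\beta^4$. Then \eqref{eq:centered} becomes
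\[
\eta^2+\eta=\alpha^4z^3+\frac{z^3}{1+\beta z},
\]
which again reduces to $\eta^2+\eta=z^3$.

The curve $\eta^2+\eta=z^3$ has genus one and a single branch point, so it is supersingular. The function $x$ has valuation $-1/2$ in the first chart and $1/2$ in the second. The charts are therefore distinct, and Lemma~\ref{lem:charts} applies.
\end{proof}

\subsection{The abelian scheme}

The local computations combine as follows.

\begin{prop}\label{prop:family}
There is a finite Galois extension $K'/K$, with smooth projective model $B$, such that $J_{K'}$ extends to a projective abelian scheme $f\colon A\to B$ with the following properties.
\begin{enumerate}
\item The action of $\Gal(K'/K)$ on $J_{K'}$ extends to $A$. It covers the action on $B$ and is compatible with the group law.
\item Two closed fibers of $f$ have different $p$-ranks.
\end{enumerate}
\end{prop}

\begin{proof}
Take $K'$ and $\mathcal C\to B$ as in Theorem~\ref{thm:stable}, with $K'$ large enough that all points of $J[\ell]$ are $K'$-rational. By Lemmas~\ref{lem:odd} and~\ref{lem:even}, every fiber of $\mathcal C$ is of compact type. So $A=\Pic^0_{\mathcal C/B}$ is a principally polarized abelian scheme, and in particular it is projective. By uniqueness of the stable extension, the Galois action on $C_{K'}$ extends to $\mathcal C$, and hence to $A$. This proves (1).

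For $p=2$, assertion (2) is contained in Lemma~\ref{lem:even}. Let $p$ be odd, and suppose that all closed fibers have the same $p$-rank. By Lemma~\ref{lem:odd}, one fiber is a polarized product $E_1\times E_2$ with $E_1$ ordinary. So the common $p$-rank is one or two.

A level $\ell$ structure on $J_{K'}$ extends over $B$ and defines a morphism $B\to\mathcal A_{2,\ell}$. By Theorem~\ref{thm:oort}, it factors through a quasi-affine scheme. Since $B$ is projective, the morphism is constant. However, the theta divisor of $E_1\times E_2$ is reducible, whereas a general closed fiber is the Jacobian of a smooth curve and has an irreducible theta divisor. This contradiction proves (2).
\end{proof}

\section{Proof of Theorem A}\label{sec:main-proof}

We now transfer the line bundle of Theorem~\ref{thm:abelian} to a blow-up of $\mathbb P^3$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $f\colon A\to B$ be as in Proposition~\ref{prop:family}, with zero section $\varepsilon$. The finite group
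\[
G=\Gal(K'/K)\times\{\pm1\}
\]
acts on the smooth projective threefold $A$. Let $\pi\colon A\to Y=A/G$ be the quotient. Then $Y$ is a normal projective threefold, and
\begin{equation}\label{eq:function-field}
k(Y)=\bigl(K(J)\otimes_KK'\bigr)^G=K(J)^{\pm}.
\end{equation}

\medskip

\noindent\textbf{Step 1.} We construct a nef Cartier divisor on $Y$ which is not $\mathbb Q$-effective.

Let $M$ be an ample line bundle on $A$, and put
\[
L_0=M\otimes[-1]^*M\otimes f^*\varepsilon^*M^{-2},
\qquad
L=\bigotimes_{\sigma\in G}\sigma^*L_0.
\]
The bundle $L_0$ is $f$-ample, symmetric, and trivial along the zero section. Every $\sigma\in G$ permutes the fibers of $f$, commutes with $[-1]$, and preserves the zero section. So $L$ has the same three properties. By Theorem~\ref{thm:abelian} and Proposition~\ref{prop:family}(2), the bundle $L$ is nef, has numerical dimension two, and is not $\mathbb Q$-effective.

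Write $L_0=\mathcal O_A(\Theta)$. Since $A$ is projective, every $G$-orbit has a $G$-invariant open neighborhood on which $\Theta$ is the divisor of a rational function $\theta$. The invariant functions $\prod_{\sigma}\sigma^*\theta$ differ on overlaps by invariant units. They define a Cartier divisor $N$ on $Y$ with $\mathcal O_A(\pi^*N)\simeq L$. By Lemma~\ref{lem:pullback}, the divisor $N$ is nef, has numerical dimension two, and is not $\mathbb Q$-effective.

\medskip

\noindent\textbf{Step 2.} We pull $N$ back to a rational threefold.

By \eqref{eq:function-field} and Proposition~\ref{prop:unirational}, there is a dominant rational map $\mathbb P^3\dashrightarrow Y$. Embed $Y$ in a projective space, and apply Theorem~\ref{thm:principalization} to the base ideal of the linear system defining this map. We obtain a composition $X\to\mathbb P^3$ of blow-ups of points and smooth curves, together with a surjective generically finite morphism $\psi\colon X\to Y$.

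Put $D=\psi^*N$. By Lemma~\ref{lem:pullback}, the divisor $D$ is nef of numerical dimension two, and $H^0(X,\mathcal O_X(mD))=0$ for every $m\geq1$. By Theorem~\ref{thm:numerical}, it is not numerically equivalent to an effective $\mathbb R$-divisor.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:all-dimensions}]
Let $(X,D)$ be as in Theorem~\ref{thm:main}. On the rational $n$-fold
\[
X\times\mathbb P^{\nu-2}\times\mathbb P^{n-1-\nu},
\]
consider $\mathcal O_X(D)\boxtimes\mathcal O(1)\boxtimes\mathcal O$. It is nef, of numerical dimension $2+(\nu-2)=\nu$. By the K\"unneth formula, none of its positive powers has a nonzero section.
\end{proof}

\section{A split projective bundle over an abelian fourfold}\label{sec:bundle}

In this last section, the ground field is an arbitrary algebraically closed field, and projective bundles parametrize quotients. We use two standard facts about an abelian surface with an ample class $H$; see \cite[Section~1.5.B]{Laz04}. Every effective divisor is nef. A real class $\gamma$ is nef if and only if $\gamma^2\geq0$ and $\gamma\cdot H\geq0$.

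\begin{proof}[Proof of Theorem~\ref{thm:bundle}]
We first choose $D_1$ and $D_2$, and then study the tautological divisor.

\medskip

\noindent\textbf{Step 1.} We construct a segment of divisors containing exactly one nef divisor.

On $S=E\times E$, let $F_1,F_2$ be fibers of the two projections, and let $\Delta_E$ be the diagonal. Put
\[
H=F_1+2F_2,
\qquad
W=F_1+F_2-\Delta_E.
\]
Then $H$ is ample, $H^2=4$, $H\cdot W=0$, and $W^2=-2$. For $s\in[1,2]$, it follows that
\begin{equation}\label{eq:thresholds}
H+sW\text{ is nef}\iff s\leq\sqrt2,
\qquad
sH+2W\text{ is nef}\iff s\geq\sqrt2.
\end{equation}
On $S\times S=E^4$, put
\[
D_s=\operatorname{pr}_1^*(H+sW)+\operatorname{pr}_2^*(sH+2W).
\]
The divisors $D_1,D_2$ are integral, and $D_s=(2-s)D_1+(s-1)D_2$. By \eqref{eq:thresholds}, the divisor $D_s$ is nef exactly for $s=\sqrt2$.

Let $\pi\colon V=\mathbb P(\mathcal O(D_1)\oplus\mathcal O(D_2))\to E^4$ be the projection, and let $\zeta$ be the tautological divisor.

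\medskip

\noindent\textbf{Step 2.} We show that $\zeta$ is pseudoeffective.

The inclusion of the $i$-th summand gives a nonzero section of $\zeta-\pi^*D_i$. Let $Z_i$ be its divisor of zeros. Then
\[
\zeta\equiv(2-\sqrt2)Z_1+(\sqrt2-1)Z_2+\pi^*D_{\sqrt2}.
\]
This is the sum of an effective $\mathbb R$-divisor and a nef $\mathbb R$-divisor.

\medskip

\noindent\textbf{Step 3.} We show that $\zeta$ is not $\mathbb Q$-effective.

For $m\geq1$, the projective bundle formula and the K\"unneth formula give
\[
H^0(V,m\zeta)=\bigoplus_{j=0}^m
H^0\bigl(S,m(H+s_jW)\bigr)\otimes H^0\bigl(S,m(s_jH+2W)\bigr),
\qquad s_j=1+\frac jm.
\]
Each $s_j$ is rational, and so differs from $\sqrt2$. By \eqref{eq:thresholds}, one of the two divisors in each summand is not nef, and therefore has no nonzero section. Hence $H^0(V,m\zeta)=0$.
\end{proof}

\end{document}
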